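\documentclass[11pt,oneside]{amsart}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\LL}{\mathbb L}
\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fG}{\mathfrak G}
\newcommand{\dt}{\otimes^{\mathrm L}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ver}{Ver}

\begin{document}

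\title{K-theory for Higman-Thompson groups and topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the K-theory of the group C*-algebras of Thompson's group $V$, of all Higman-Thompson groups $V_{n,r}$, and of the topological full groups of Cantor minimal systems.
\end{abstract}

\maketitle

\setlength{\parindent}{0cm} \setlength{\parskip}{0.25cm}

\section{Introduction}

Thompson's group $V$ consists of those homeomorphisms of the space of infinite binary words which locally replace one prefix by another. With $n$ letters and $r$ copies of the space of words, one gets the Higman-Thompson group $V_{n,r}$. These are instances of the topological full group $\mathsf F(G)$ of an ample groupoid $G$, that is, the group of compact open bisections with full source and range. Applied to Cantor minimal systems, the same construction produced the first finitely generated infinite simple amenable groups \cite{JM}.

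Our aim is to find the K-theory of the C*-algebras of such groups. The Baum-Connes conjecture has been known for $V$ since \cite{Far}, but to our knowledge neither of its two sides has been computed, for $V$ or for the other groups treated here. The closest earlier results concern group homology. Brown showed that $V$ is rationally acyclic \cite{Bro}, Szymik and Wahl identified the integral homology of $V_{n,r}$ \cite{SW}, and Li extended this to topological full groups \cite{Li2}. Rationalized algebraic K-theory is studied in \cite{GV,MN}. The equivariant Chern character \cite{Luc} converts the homology of centralizers into K-theory, but only after tensoring with $\Q$. We obtain integral answers, as Li does for Lamplighter groups \cite{Li1}.

We need some notation. Put $\N=\{1,2,\dotsc\}$ and $\N_0=\N\cup\{0\}$. Let $\Lambda=\bigoplus_{k\ge0}R(\Sym_k)=\Z[h_1,h_2,\dotsc]$ be the ring of symmetric functions, where $h_k$ is the trivial representation of $\Sym_k$. The power sums $\psi_k\in\Lambda$ are defined by $h(t):=\sum_{k\ge0}h_kt^k=\exp(\sum_{k\ge1}\psi_kt^k/k)$. For a commutative monoid $(S,+,0)$, let $\Lambda[S]$ be the free $\lambda$-ring on the ring $\Z[S]$. It is generated by symbols $f[a]$, for $f\in\Lambda$ and $a\in S$. The relations say that $f\mapsto f[a]$ is a ring homomorphism, that $h_k[0]=1$, and that $f[a+b]=\sum f'[a]f''[b]$ if $\sum f'\otimes f''$ is induced from $f\in R(\Sym_k)$ along the diagonal of $\Sym_k\times\Sym_k$. Giving $h_k[a]$ degree $ka$ defines a grading $\Lambda[S]=\bigoplus_{a\in S}\Lambda[S]_a$. For $m\in\N$, set
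$$
 T_m:=\bigoplus_{p\mid m,\ p\text{ prime}}\ \ \bigoplus_{i\in\N}\ \ \bigoplus_{\N}\ \Z/p^i .
$$
Our ample groupoids $G$ are second countable and Hausdorff, and their unit space $X$ is a Cantor space. We write $H_*(G)$ for groupoid homology \cite{Mat12}. $G$ is purely infinite minimal if for all clopen $U,U'\subseteq X$ with $U'\ne\emptyset$, some compact open bisection has source $U$ and range inside $U'$.

\begin{theorem}\label{THM:main}
Let $G$ be purely infinite minimal with torsion-free isotropy groups. Suppose that $H_0(G)$ has finite order $m$ and that $H_q(G)=0$ for $q\geq1$. Let $S$ be the monoid obtained by adjoining a new neutral element to $H_0(G)$. If $\Gamma=\mathsf F(G)$ satisfies the Baum-Connes conjecture, then
$$
 K_0(C^*_\lambda(\Gamma))\cong\Lambda[S]_{[X]}\oplus T_m,\qquad K_1(C^*_\lambda(\Gamma))\cong T_m .
$$
\end{theorem}

All hypotheses hold for the groupoid of an irreducible shift of finite type whose matrix $A$ satisfies $\det(1-A)\neq0$, with $m=|\det(1-A)|$. Indeed, the isotropy groups are trivial or infinite cyclic, the homology is computed in \cite{Mat12}, and the groupoid is purely infinite minimal and $\Gamma$ has the Haagerup property by \cite{Mat15}, so that \cite{HK} applies. This includes $V_{n,r}$, for which $(H_0(G),[X])=(\Z/(n-1),r)$.

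\begin{corollary}\label{COR:HT}
For $n\ge2$ and $r\ge1$, and with $S$ obtained from $\Z/(n-1)$ as above, we have
$$
 K_0(C^*_\lambda(V_{n,r}))\cong\Lambda[S]_{r}\oplus T_{n-1},\qquad K_1(C^*_\lambda(V_{n,r}))\cong T_{n-1}.
$$
In particular, $C^*_\lambda(V_{n,r})$ determines the set of prime divisors of $n-1$.
\end{corollary}

For $V=V_{2,1}$, the answer can be expressed by functions on a full shift. For a prime $p$, let $\Delta_p$ be the set of $x\in\{0,1\}^\N$ with $x_{pk}=x_k$ for all $k$.

\begin{corollary}\label{COR:V}
We have $K_1(C^*_\lambda(V))=0$ and
$$
 K_0(C^*_\lambda(V))\cong\big\{f\colon\{0,1\}^\N\to\Q\text{ locally constant}:\ f(0,0,\dotsc)=0,\ f(\Delta_p)\subseteq\Zp\text{ for all primes }p\big\}.
$$
The unit corresponds to the function $x_1$, and the canonical trace to evaluation at $(1,0,0,\dotsc)$.
\end{corollary}

Thus $K_0(C^*_\lambda(V))$ is torsion-free but not free, because $x_1(1-x_p)$ is divisible by every power of $p$.

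Our second theorem concerns amenable groups. Let $J_k$ be the ideal of $\Lambda[S]$ generated by the $\psi_k[a]$ with $a\neq0$. For a finite set $F\subseteq\N$, let $J_F$ be the product of the ideals $J_k$, $k\in F$, with $J_\emptyset=\Lambda[S]$.

\begin{theorem}\label{THM:Cantor}
Let $\Gamma$ be the topological full group of a minimal homeomorphism $\varphi$ of a Cantor space $X$, and let $S$ be the positive cone of the dimension group $C(X,\Z)/(1-\varphi_*)C(X,\Z)$. Then, for $i=0,1$,
$$
 K_i(C^*_\lambda(\Gamma))\cong\bigoplus_{F\subseteq\N\text{ finite},\ |F|\equiv i\bmod2}(J_F)_{[X]} .
$$
\end{theorem}

These groups are torsion-free, and by \cite{GPS} they depend only on the strong orbit equivalence class of $\varphi$.

Two of our steps have counterparts in \cite{Li1} (see also its extension in \cite{CEKN}). The first is to let the Going-Down principle \cite{CEO} reduce everything to locally finite groups of lamp configurations. The second is to compare an infinite tensor product with a smaller model, by a triangular substitution in a single factor (the factor-by-factor comparison follows \cite{Li1}), and to expand it as a sum over finite sets. The formula of \cite{Li1} itself is not available, since a simple group like $V$ has no normal subgroup of lamps. Instead, we let $\mathsf F(G)$ act on an infinite simplex whose stabilizers are lamp groups. This is an unstable, equivariant variant of the use of the nerve of $G$ in \cite{Li2}. An infinite tensor product then appears at each prime, with factors indexed by cycle lengths.

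\section{K-theory for certain lamp groups and general topological full groups}

We begin with a general setting. All rings are commutative. Recall that $W(R)=\operatorname{Hom}(\Lambda,R)$ is the ring of big Witt vectors over $R$ (see \cite{Haz}). The ghost components $x\mapsto x(\psi_k)$ are ring homomorphisms, and they determine $x$ if $R$ is torsion-free. Let $L$ be the left adjoint of $W$ (see \cite{BW}). Then $\Lambda[S]=L(\Z[S])$, and $\Lambda[\N_0^r]=\Lambda^{\otimes r}$.

For a discrete groupoid $\fG$, let $\bK(\fG)$ be the K-theory spectrum of its maximal C*-category. This defines a lax symmetric monoidal functor from the $(2,1)$-category of groupoids to $KU$-modules \cite{DL,LN,BEL}. Its homotopy groups are $K_*(\fG)=\bigoplus_{[Y]\in\pi_0\fG}K_*(C^*(\operatorname{Aut}Y))$. In particular, a symmetric monoidal groupoid yields a commutative $KU$-algebra.

Let $Z$ be a second countable, totally disconnected, locally compact Hausdorff space. Let $\fE(Z)$ be the groupoid whose objects are local homeomorphisms $Y\to Z$ with $Y$ compact Hausdorff, and whose morphisms are homeomorphisms over $Z$. It is symmetric monoidal under disjoint union, and functorial for local homeomorphisms $Z\to Z'$. Counting points in fibres identifies $\pi_0\fE(Z)$ with $C_c(Z,\N_0)$. The automorphism group belonging to $f\in C_c(Z,\N_0)$ is the locally finite lamp group $\prod_{k\ge1}C(f^{-1}(k),\Sym_k)$. As in \cite{Wan}, it pays to treat all symmetric groups at once.

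\begin{lemma}\label{LEM:lamps}
We have $K_1(\fE(Z))=0$, and there is a natural isomorphism of graded rings $\Lambda[C_c(Z,\N_0)]\cong K_0(\fE(Z))$.
\end{lemma}

\begin{proof}
Let $\fG$ be any symmetric monoidal groupoid with locally finite automorphism groups. By continuity of K-theory, $K_1(\fG)=0$, and the Hattori-Stallings rank embeds the ring $K_0(\fG)$ into the complex monoid algebra on the isomorphism classes of pairs $(Y,\eta)$, $\eta\in\operatorname{Aut}Y$. For the groupoid $\mathrm{Fin}$ of finite sets, we have $K_0(\mathrm{Fin})=\Lambda$, and $\psi_k$ goes to the class of a $k$-cycle.

An object $Y$ of $\fG$ defines a symmetric monoidal functor $\mathrm{Fin}\to\fG$, and hence a Witt vector $\chi(Y)\in W(K_0(\fG))$. Its $k$-th ghost component is the class of the cyclic permutation of $k$ copies of $Y$. Therefore $\chi$ is a monoid homomorphism from $\pi_0\fG$ to the multiplicative monoid of $W(K_0(\fG))$. By adjunction we get a natural graded homomorphism $\Lambda[\pi_0\fG]\to K_0(\fG)$. It is bijective for $\fG=\mathrm{Fin}^r$, where both sides are $\Lambda^{\otimes r}$.

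Each finite family $\cP$ of disjoint non-empty compact open subsets of $Z$ gives a functor $\mathrm{Fin}^{\cP}\to\fE(Z)$. As $\cP$ is enlarged and refined, these functors exhaust the isomorphism classes and the automorphism groups. So the lemma follows by passing to the direct limit.
\end{proof}

From now on, $G$ has torsion-free isotropy groups and $\Gamma=\mathsf F(G)$. Let $G^{(\bullet)}$ be the nerve of $G$, and set
$$
 M_\bullet=C_c(G^{(\bullet)},\N_0),\qquad S=\pi_0M_\bullet,\qquad A_\bullet=\Lambda[M_\bullet],\qquad\cA_\bullet=\bK(\fE(G^{(\bullet)})).
$$
Thus $S$ is the type semigroup of $G$. Objects $\pi\colon Y\to X$ and $\pi'\colon Y'\to X$ are joined by a $1$-simplex if and only if there are a homeomorphism $\alpha\colon Y\to Y'$ and a continuous map $\omega\colon Y\to G$ with $s\omega=\pi$ and $r\omega=\pi'\alpha$. This is already an equivalence relation, so it describes equality in $S$. The simplicial objects $\fE(G^{(\bullet)})$, $A_\bullet$ and $\cA_\bullet$ are graded by $S$. By Lemma~\ref{LEM:lamps}, $\pi_0\cA_\bullet=A_\bullet$ and $\pi_1\cA_\bullet=0$. Let $K^{\rm top}_*(\Gamma)$ be the domain of the Baum-Connes assembly map.

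\begin{proposition}\label{PROP:down}
$K^{\rm top}_*(\Gamma)$ is the component of degree $[X]$ of $\pi_*|\cA_\bullet|$.
\end{proposition}

\begin{proof}
Let $\Xi$ be the set of continuous sections $\omega\colon X\to G$ of the source map, and write $\omega.x=r(\omega(x))$. With the product $(\omega\gamma)(x)=\omega(\gamma.x)\gamma(x)$, this is a monoid whose group of units is $\Gamma$. So $\Gamma$ acts on $\Xi$ from the right. A tuple $\underline\omega=(\omega_0,\dotsc,\omega_q)$ defines a local homeomorphism
$$
 \pi_{\underline\omega}\colon X\to G^{(q)},\quad x\mapsto\big(\omega_0(x)\omega_1(x)^{-1},\dotsc,\omega_{q-1}(x)\omega_q(x)^{-1}\big),
$$
to be read as $x\mapsto\omega_0.x$ if $q=0$. Since $\pi_{\underline\omega\gamma}(x)=\pi_{\underline\omega}(\gamma.x)$, we get a map of simplicial groupoids
$$
 \Xi^{\bullet+1}\rtimes\Gamma\longrightarrow\fE(G^{(\bullet)})_{[X]}.
$$
It is an equivalence in every degree. Indeed, suppose that $\pi_{\underline\omega'}=\pi_{\underline\omega}\circ\alpha$ for a homeomorphism $\alpha$. Then $\gamma(x)=\omega_i(\alpha(x))^{-1}\omega_i'(x)$ does not depend on $i$, and $\gamma$ is the only element of $\Gamma$ which induces $\alpha$ and satisfies $\underline\omega'=\underline\omega\gamma$. Moreover, by the description of $S$, every object of degree $[X]$ is isomorphic to some $(g_1,\dotsc,g_q)\colon X\to G^{(q)}$ whose last vertex is $r\circ\omega_q$ with $\omega_q\in\Xi$. This object is $\pi_{\underline\omega}$ for $\omega_{i-1}(x)=g_i(x)\omega_i(x)$.

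Hence $\pi_*|\cA_\bullet|_{[X]}$ is the equivariant K-homology, in the sense of \cite{DL}, of $|\Xi^{\bullet+1}|$. This is the classifying space for the family $\mathcal F$ of subgroups having a fixed point in $\Xi$. By the equivalence above, all groups in $\mathcal F$ are locally finite.

Every finite subgroup $H\subseteq\Gamma$ lies in $\mathcal F$. To see this, let $\eta\in H$ satisfy $\eta.x=x$. Then $\eta(x)$ is an isotropy element of finite order, and hence a unit. As $X$ is open in $G$, $\eta$ takes unit values near $x$. So every point has a clopen neighbourhood meeting each $H$-orbit at most once. By compactness, there is a clopen set $O$ meeting each orbit exactly once. The formula $\omega(\eta.x)=\eta(x)^{-1}$, for $\eta\in H$ and $x\in O$, now gives a well-defined $H$-fixed element of $\Xi$.

Locally finite groups satisfy the Baum-Connes conjecture. By the transitivity principle \cite{LR}, which is the homological form of Going-Down, $\underline E\Gamma\to|\Xi^{\bullet+1}|$ is therefore an isomorphism in equivariant K-homology. The equivariant K-homology of $\underline E\Gamma$ is $K^{\rm top}_*(\Gamma)$ by \cite{Kra}.
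\end{proof}

Let $(N,d)$ be the normalized chain complex of $A_\bullet$. It is a torsion-free differential graded algebra under the shuffle product, and we denote its homology by $\cH_*$. The skeletal filtration of $|\cA_\bullet|$ gives a convergent multiplicative spectral sequence with $E^2_{q,2j}=\cH_q$ and $E^2_{q,2j+1}=0$.

To control it we use the Bockstein spectral sequence at a prime $p$. Put $N^{(i)}=\{c\in N:dc\in p^iN\}$. The $i$-th Bockstein page, $i\ge1$, is the $\Fp$-algebra
$$
 \mathsf B^i=N^{(i)}\big/\big(pN^{(i-1)}+p^{1-i}dN^{(i-1)}\big),
$$
with differential $\beta_i=p^{-i}d$. Bockstein pages commute with derived tensor products and direct limits. They are invariant under \emph{mod $p$ equivalences}, i.e., maps which become quasi-isomorphisms after applying $\dt\Fp$.

\begin{proposition}\label{PROP:collapse}
Assume one of the following.
\begin{enumerate}
\item[(a)] $\cH_q$ is a direct sum of finite cyclic groups for $q\ge1$, and at every prime, all Bockstein pages are generated as algebras in degrees $0$ and $1$.
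\item[(b)] $\cH_*$ is torsion-free, and it is the exterior algebra over $\cH_0$ on $\cH_1$.
\end{enumerate}
Then $K_i^{\rm top}(\Gamma)\cong\bigoplus_{q\equiv i\bmod2}(\cH_q)_{[X]}$.
\end{proposition}

\begin{proof}
Say that $x\in\pi_q|\cA_\bullet|$ \emph{represents} $\xi\in\cH_q$ if $x$ comes from an element of $\pi_q(\mathrm{sk}_q)$ whose image in $\pi_q(\mathrm{sk}_q/\mathrm{sk}_{q-1})=N_q$ is a cycle in the class $\xi$. It suffices to find homomorphisms $\sigma_q\colon\cH_q\to\pi_q|\cA_\bullet|$ such that $\sigma_q(\xi)$ represents $\xi$. For then all differentials vanish and the filtration splits, and we can project to degree $[X]$ and apply Proposition~\ref{PROP:down}. For $\sigma_0$ we take the edge map.

(b) The classes in $\cH_0$ and $\cH_1$ are permanent cycles. They generate, so the spectral sequence collapses and $\pi_*|\cA_\bullet|$ is torsion-free. In particular, elements of odd degree have square zero. The lowest filtration steps are a subring $\cH_0\subseteq\pi_0|\cA_\bullet|$ and an $\cH_0$-submodule $\cH_1\subseteq\pi_1|\cA_\bullet|$. These inclusions extend to an algebra homomorphism $\sigma_*$ on the exterior algebra.

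(a) As $\sigma_q$ can be defined on one cyclic summand at a time, it is enough to prove the following claim: if $q\ge1$ and $\xi\in\cH_q$ is killed by $p^i$, then $\xi$ is represented by an element killed by $p^i$.

Suppose first that $\xi=[p^{-i}d(c_0\dotsm c_q)]$ with $c_j\in N_1^{(i)}$. We view $c_j$ as an element of $A_1$ with faces $p^ib_j$ and $0$. Let $\cD_\bullet$ be the simplicial $KU$-module freely generated by the pair of face maps $p^i,0\colon KU\rightrightarrows KU$. Then $\cD_l=KU^{l+1}$, $|\cD_\bullet|=KU/p^i$, and the normalized complex of $\pi_0\cD_\bullet$ is $p^i\colon\Z\to\Z$. Each pair $(c_j,b_j)$ gives a map $\cD_\bullet\to\cA_\bullet$. Their product is a map $\cD_\bullet^{\otimes(q+1)}\to\cA_\bullet$, and $\xi$ lies in its image on $E^2$.

Multiplication by $p^i$ is null on $KU/p^i$, by the universal coefficient theorem. So $|\cD_\bullet^{\otimes(q+1)}|$ is a sum of $2^q$ shifts of $KU/p^i$. The total homology of $\pi_0\cD_\bullet^{\otimes(q+1)}$ is $(\Z/p^i)^{2^q}$. Comparing orders, we see that the spectral sequence of this model collapses. All its classes are therefore represented, by elements killed by $p^i$, and the same follows for $\xi$.

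In general, $\xi=[p^{-i}dc]$ for some $c\in N^{(i)}_{q+1}$. By assumption, $c$ differs from a sum of products as above by $pc'+p^{1-i}dc''$, with $c',c''\in N^{(i-1)}$. Hence $\xi$ differs from a sum of classes already treated by $[p^{1-i}dc']$, which is killed by $p^{i-1}$. The claim follows by induction on $i$.
\end{proof}

\section{K-theory for Higman-Thompson groups}

In this section, $G$ is as in Theorem~\ref{THM:main}, and $\Sigma=H_0(G)$. Let $a,b\in S\setminus\{0\}$. Write $a$ as a sum of $l$ classes of clopen sets, and cut a clopen summand of $b$ into $l+1$ non-empty pieces. Pure infiniteness then gives $c\ne0$ with $a+c=b$. So $S\setminus\{0\}$ is a group. It must be the Grothendieck group of $S$, which is $\Sigma$. Hence $S$ is the monoid in Theorem~\ref{THM:main}. The neutral element of $\Sigma$ gives an idempotent $e\in\Z[S]$, and $\Z[S]=\Z\times\Z[\Sigma]$.

\begin{lemma}\label{LEM:resolution}
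The map $\Z[M_\bullet]\to\Z[S]$ is a weak equivalence of simplicial rings.
\end{lemma}

\begin{proof}
For a simplicial commutative monoid, inverting $\pi_0$ in its homology yields the homology of its degreewise group completion \cite{Qui}. Here the group completion is $C_c(G^{(\bullet)},\Z)$, with homotopy groups $H_*(G)$, so it is weakly equivalent to the discrete group $\Sigma$. Thus our map is a weak equivalence after inverting $e$.

It remains to show that $B=\Z[M_\bullet][(1-e)^{-1}]$, which has $H_0(B)=\Z$, has no higher homology. Let $\Z[M_\bullet]\to\Z$ send all non-zero elements of $M_q$ to zero. The algebra $\Tor_*^{\Z[M_q]}(\Z,\Z)$ is the direct limit of the exterior algebras on $\Z^\cP$, with $\cP$ as in the proof of Lemma~\ref{LEM:lamps}. A connecting map vanishes in positive degrees once every member of $\cP$ is properly subdivided. This can be arranged, because $G^{(q)}$ has no isolated points. Hence $\Z\dt_B\Z\simeq\Z$, so that the fibre $I$ of $B\to\Z$ satisfies $I\dt_B\Z\simeq0$. A lowest non-zero homology group of $I$ would survive in $I\dt_B\Z$. Therefore $I\simeq0$.
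\end{proof}

Fix a prime $p$. Let $W_p$ be the functor of $p$-typical Witt vectors on $\Zp$-algebras, with Verschiebung $\Ver$ and Teichm\"uller map $[\,\cdot\,]$. Let $L_p$ be its left adjoint. The zeroth coordinate gives a natural homomorphism $B\to L_pB$. Let $\LL$ and $\LL_p$ be the left derived functors of $L$ and $L_p$ on simplicial rings (see \cite[\S\S~5.5.8--5.5.9]{Lur}). Since $L$ and $L_p$ preserve colimits and take polynomial rings to polynomial rings, $\LL$ and $\LL_p$ preserve homotopy colimits. They can be computed degreewise on simplicial rings whose terms are direct limits of polynomial rings. In particular, $A_\bullet\simeq\LL\Z[S]$ by Lemma~\ref{LEM:resolution}, and $\cH_0=\Lambda[S]$.

For $\Q$-algebras $R$, the ghost components give $W(R)\cong R^\N$. For $\Zp$-algebras, $W(R)\cong\prod_{p\nmid k}W_p(R)$, where the $k$-th factor carries the ghost components with indices $k,pk,p^2k,\dotsc$ (see \cite{Haz}). Put $Q=L_p\Z[M_\bullet]\simeq\LL_p\Z[S]$. Write $Q=\Zp\oplus Q_+$, where $Q_+$ is the sum of the components of non-zero $S$-degree. We obtain
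\begin{equation}\label{EQ:tensor}
 A_\bullet\otimes\Q\simeq\bigotimes_{k\in\N}\Q[S],\qquad
 A_\bullet\otimes\Zp\cong\bigotimes_{p\nmid k}Q\cong\bigoplus_{F\subseteq\N\setminus p\N\text{ finite}}Q_+^{\otimes F},
\end{equation}
where $S$-degrees in the $k$-th factor are multiplied by $k$. So $\cH_q$ is a torsion group for $q\ge1$, and we are left with understanding the single factor $Q$.

The triangular substitution is contained in the next lemma, a derived form of the \'etale invariance of Buium's jet spaces \cite{Bui}.

\begin{lemma}\label{LEM:triangular}
Let $B$ be a ring, $g\in B[u]$ a non-zero-divisor, and $B'=B[u]/(g)$. If the derivative $g'$ is invertible in $B'/pB'$, then $B'\dt_B\LL_pB\to\LL_pB'$ is a mod $p$ equivalence.
\end{lemma}

\begin{proof}
As $\LL_p$ preserves homotopy pushouts, $\LL_pB'$ is the derived quotient of $(\LL_pB)[u_0,u_1,\dotsc]$ by the coordinates $g_0,g_1,\dotsc$ of the Witt vector $g(u)$, where $u=(u_0,u_1,\dotsc)$. Let $C_j$ be obtained by using only $u_0,\dotsc,u_j$ and $g_0,\dotsc,g_j$. Then $C_0=B'\dt_B\LL_pB$.

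Let $j\ge1$. In characteristic $p$, we have $(\Ver^jy)^2=p^j\Ver^j(y^2)\equiv0$ and $b\Ver^j[c]\equiv\Ver^j[b_0^{p^j}c]$ modulo the image of $\Ver^{j+1}$. Taylor expansion around $(u_0,\dotsc,u_{j-1},0,\dotsc)$ therefore gives
$$
 g_j\equiv g'(u_0)^{p^j}u_j+(\text{a polynomial in }u_0,\dotsc,u_{j-1})\pmod p .
$$
The coefficient of $u_j$ is invertible in $H_0(C_{j-1})/p$. So $C_{j-1}\to C_j$ is a mod $p$ equivalence, and we pass to the limit.
\end{proof}

Our small models are the simplicial rings $P_n=\LL_p(\Z[z]/(nz))$.

\begin{lemma}\label{LEM:model}
Let $n=p^a$ with $a\ge1$. The homology groups of $P_n$ are direct sums of cyclic $\Zp$-modules. For every $i\ge1$, the algebra $\mathsf B^i(P_n)$ is generated in degrees $0$ and $1$, and $\beta_i$ is non-zero in degree $1$.
\end{lemma}

\begin{proof}
Let $\cO=\Zp[z_0,z_1,\dotsc]$ be the Hopf algebra of the additive group of $W_p$, with $z_j$ of weight $p^j$. Then $P_n$ is the bar construction $\cO\dt_\cO\Zp$, formed along the endomorphism of $\cO$ given by multiplication by $n$ on $W_p$. This is a simplicial bicommutative Hopf algebra, connected and of finite type with respect to weight. The first assertion follows.

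We use the following standard fact (compare \cite{Smi}). \emph{Let $C\to D$ be a map of connected, weight-graded, bicommutative Hopf algebras of finite type over $\Fp$, with $C$ a polynomial algebra. Then $\Tor^C_*(D,\Fp)$ is the exterior algebra over $\Tor_0$ on $\Tor_1$.} To prove it, let $C'$ be the Hopf kernel and $D'=C\otimes_{C'}\Fp$ the image. By \cite{MM}, $C$ is free over $C'$, $D$ is free over $D'$, and the integral domain $C'$ is polynomial by Borel's theorem. So $\Tor_*^C(D,\Fp)=(D\otimes_{D'}\Fp)\otimes\Tor_*^{C'}(\Fp,\Fp)$, and the last factor is exterior on classes of degree one.

This fact applies directly to $\mathsf B^1(P_n)$. Suppose that $\mathsf B^i$ is exterior over $D=\mathsf B^i_0$ on $\mathsf B^i_1$. The page $\mathsf B^i$ is a differential bicommutative Hopf algebra. By the structure theorem for Hopf modules, $\mathsf B^i_1=D\otimes U$, where $U$ is the space of coinvariants. By cocommutativity, $U$ consists of primitive elements, and hence so does $\beta_i(U)$. Thus $\beta_i$ defines a Hopf algebra map from the polynomial algebra $C$ on $U$ to $D$, and $(\mathsf B^i,\beta_i)$ is the Koszul complex computing $\Tor_*^C(D,\Fp)$. So $\mathsf B^{i+1}$ is exterior as well. This proves the second assertion.

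The third assertion says that $H_0(P_n)$ has a direct summand $\Z/p^i$ for every $i$. Since $H_0(P_n)$ is a direct sum of cyclic modules, it is enough to find such summands in its infinite tensor power
$$
 L(\Z[z]/(nz))\otimes\Zp=(\Lambda\otimes\Zp)/\mathfrak a .
$$
Here $\mathfrak a$ is the homogeneous ideal generated by the coefficients of $h(t)^n-1$. Let $k=p^j$, $j\geq0$.

Differentiating $h(t)^n=1$ gives $nkh_k=0$. Consider the divided power algebra
$$
 \Zp\langle y\rangle/(ny)=\Zp\oplus\bigoplus_{l\ge1}(\Zp/nl)\,y^{[l]}.
$$
The homomorphism $h_l\mapsto y^{[l]}$ sends $h(t)^n$ to $\sum_l n^ly^{[l]}t^l=1$, so it kills $\mathfrak a$. Hence $h_k$ generates a direct summand of order $p^{a+j}$.

Now let $j<a$. Then $h(t)^n\equiv1$ modulo $(p,t^{k+1})$. So modulo $t^{k+1}$, the series $\log h(t)^n$ is the product of $h(t)^n-1$ and a series with $p$-integral coefficients. Its $k$-th coefficient $p^{a-j}\psi_k$ therefore lies in $\mathfrak a$. The homomorphism $\Lambda\otimes\Zp\to\Z/p^{a-j}$, $h_l\mapsto1$, sends $\psi_k$ to $1$. It sends $h(t)^n$ to $(1-t)^{-n}$, which is $1$ modulo $t^{k+1}$ because $p^{a-j}$ divides $\binom nl$ for $1\le l\le k$. So it kills the weight $k$ part of $\mathfrak a$. Hence $\psi_k$ generates a direct summand of order $p^{a-j}$.
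\end{proof}

Write $\Sigma$ as a product of cyclic groups of prime power order. Let $P$ be the tensor product of the $P_n$, where $n$ runs through the orders of those factors which are $p$-groups. So $P=\Zp$ if $p\nmid m$. Put $Q^\times=\LL_p\Z[\Sigma]$.

\begin{lemma}\label{LEM:factor}
The canonical map $Q\to\Zp\times Q^\times$ is a mod $p$ equivalence. Moreover, there are a map of simplicial rings $P\to Q^\times$ and finitely many elements of $H_0(Q^\times)$ which define a mod $p$ equivalence $P^{\oplus l}\to Q^\times$, with $l\ge1$.
\end{lemma}

\begin{proof}
For the first statement, apply Lemma~\ref{LEM:triangular} to $B=\Z[S]$, with $g=eu-1$ and with $g=(1-e)u-1$.

As $\LL_p$ preserves derived tensor products, we may assume in the second statement that $\Z[\Sigma]=\Z[u]/(u^n-1)$ for a prime power $n$. If $p\nmid n$, apply Lemma~\ref{LEM:triangular} with $B=\Z$. So let $p\mid n$. Then $Q^\times$ is the coordinate ring of the derived fibre of $x\mapsto x^n$ over $1\in W_p$. Since $x_0$ is invertible there, we may restrict to the open subscheme of vectors $x=[x_0](1+\Ver y)$, with $x_0\in\mathbb G_m$ and $y\in W_p$. From $\Ver y\cdot\Ver y'=p\Ver(yy')$ we get
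$$
 x^n=[x_0^n]\big(1+\Ver(n\,g(y))\big),\qquad g(y)=\frac{(1+py)^n-1}{pn}=\sum_{j=1}^n\binom{n-1}{j-1}\frac{p^{j-1}}{j}\,y^j\in\Z[y].
$$
Hence $Q^\times\simeq\Z[x_0]/(x_0^n-1)\otimes\LL_p\big(\Z[y]/(n\,g(y))\big)$.

We have $\Z[y]/(n\,g(y))=B[y]/(g(y)-z)$ for $B=\Z[z]/(nz)$. The element $g(y)-z$ is a non-zero-divisor, being coprime to $nz$ in $\Z[y,z]$, and $g'\equiv1$ modulo $p$. By Lemma~\ref{LEM:triangular}, the second tensor factor receives a mod $p$ equivalence from $\Z[y]\dt_{\Z[z]}P_n$, where $z\mapsto g(y)$. Modulo $p$, we have $g\equiv y$ for odd $p$ and $g\equiv y+y^2$ for $p=2$. So $\Fp[y]$ is free over $\Fp[z]$, with basis $\{1\}$ or $\{1,y\}$. The products of this basis with $1,x_0,\dotsc,x_0^{n-1}$ are the required elements.
\end{proof}

\begin{proposition}\label{PROP:homology}
Condition (a) of Proposition~\ref{PROP:collapse} holds, and $(\cH_q)_{[X]}\cong T_m$ for all $q\ge1$. If $p\nmid m$, then $\cH_0$ has no $p$-torsion.
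\end{proposition}

\begin{proof}
By Lemmas~\ref{LEM:model} and \ref{LEM:factor}, $\mathsf B^i(Q)=\Fp\times\mathsf B^i(Q^\times)$ is generated in degrees $0$ and $1$. By \eqref{EQ:tensor}, so is $\mathsf B^i(A_\bullet)$.

Call a complex of $\Zp$-modules \emph{tame} if, in the derived category, it receives a mod $p$ equivalence from a direct sum of shifts of cyclic modules. The homology of the cone of such a map is a $\Q$-vector space, so the connecting maps in the long exact sequence vanish. Hence the torsion in the homology of a tame complex is a direct sum of cyclic groups. Direct sums and derived tensor products of tame complexes are tame, and $Q^\times$ is tame by the two lemmas.

The map $Q_+\to Q^\times$ is a mod $p$ equivalence, so its cone is rational. In rational homology, it is the restriction of the surjection $\bigotimes_{\N_0}\Q[S]\to\bigotimes_{\N_0}\Q[\Sigma]$ to an ideal containing $e$. It is therefore onto, as $e\mapsto1$. So the map from $Q^\times$ to the cone is zero, and there is a section $Q^\times\to Q_+$ in the derived category. Thus $Q_+$ is tame, and by \eqref{EQ:tensor} so is $A_\bullet\otimes\Zp$. This holds for every $p$, and $\cH_q$ is torsion for $q\ge1$. We have proved (a).

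If $p\nmid m$, the mod $p$ homology of $A_\bullet$ is concentrated in degree $0$, so $\cH_*$ has no $p$-torsion. Now let $p\mid m$ and $i,q\ge1$. The number of summands $\Z/p^i$ in $(\cH_q)_{[X]}$ is the rank of $\beta_i\colon\mathsf B^i_{q+1}\to\mathsf B^i_q$ in $S$-degree $[X]$. By the two lemmas, there is an $S$-homogeneous $\xi\in\mathsf B^i_1(Q_+)$ with $\beta_i\xi\ne0$. Let $F\subseteq\N\setminus p\N$ have $q+1$ elements, one of which is $1$. Then $\beta_i(\xi^{\otimes F})\ne0$ in $\mathsf B^i_q(Q_+^{\otimes F})$, since the terms given by the Leibniz rule are non-zero and have different multidegrees. Through $\Z[S]\to H_0(Q)$, the group $\Sigma$ acts on $\mathsf B^i(Q_+)\cong\mathsf B^i(Q^\times)$, commuting with $\beta_i$ and translating $S$-degrees. Acting on the factor $k=1$, we can move $\xi^{\otimes F}$ into $S$-degree $[X]$. There are infinitely many $F$, so the rank is countably infinite.
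\end{proof}

Propositions~\ref{PROP:collapse} and \ref{PROP:homology}, together with $\cH_0=\Lambda[S]$ and $\bigoplus_\N T_m\cong T_m$, prove Theorem~\ref{THM:main} and hence Corollary~\ref{COR:HT}.

\begin{proof}[Proof of Corollary~\ref{COR:V}]
Here $m=1$, so $T_m=0$ and $\Z[S]=\Z[e]/(e^2-e)$. By Proposition~\ref{PROP:homology}, $E=\Lambda[S]$ is torsion-free. By \eqref{EQ:tensor}, $E\otimes\Q$ is the ring of locally constant functions $\{0,1\}^\N\to\Q$, with $\psi_k[e]=x_k$.

Every point of $\Delta_p$ is the ghost vector of an idempotent in $W(\Zp)=\prod_{p\nmid k}W_p(\Zp)$. So restriction defines a homomorphism $\rho$ from $E\otimes\Zp$ to the ring of locally constant functions $\Delta_p\to\Zp$. It is onto, because the $x_k$ generate the target. By \eqref{EQ:tensor} and Lemma~\ref{LEM:factor}, $E/pE=\bigotimes_{p\nmid k}\Fp[x_k]/(x_k^2-x_k)$, so $\rho$ is bijective modulo $p$. As the target is torsion-free, $\ker\rho$ is $p$-divisible. It therefore contains every locally constant rational function which vanishes on $\Delta_p$. We conclude that $E\otimes\Zp=\{f:f(\Delta_p)\subseteq\Zp\}$. Now $E$ is the intersection of these rings, and $E_{[X]}$ is the kernel of evaluation at $(0,0,\dotsc)$.

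Finally, the isomorphism $E_{[X]}\to K_0(C^*_\lambda(V))$ is the edge map, so it is induced by the inclusions of the stabilizers of points of $\Xi$. Under the Hattori-Stallings rank in Lemma~\ref{LEM:lamps}, an element $\eta$ of such a stabilizer corresponds to $\prod_kx_k$, where $k$ runs through the lengths of the $\eta$-orbits in $X$. This function is $x_1$ for $\eta=1$, and otherwise it vanishes at $(1,0,0,\dotsc)$. This identifies the unit and the trace.
\end{proof}

\section{K-theory for full groups of Cantor minimal systems}

Let $G=\Z\ltimes X$ be the transformation groupoid of $\varphi$. Choose successively finer Kakutani-Rokhlin partitions $\cP_n$ which generate the topology and whose bases $B_n$ decrease to a point \cite{HPS}. If $\cP_n$ has $r_n$ towers, then $S=\varinjlim\N_0^{r_n}$ is the positive cone of the dimension group. Put $b_n=[B_n]=(1,\dotsc,1)\in\N_0^{r_n}$. By minimality, every non-empty clopen set contains a translate of some $B_n$. Hence $J_k$ is the increasing union of the ideals $\psi_k[b_n]\Lambda[S]$. The ring $\Lambda[S]$ is a direct limit of polynomial rings, so it is a torsion-free integral domain. Moreover $\psi_k[b_n]\neq0$, since $S\to\{0\}$ induces a homomorphism $\Lambda[S]\to\Z$ sending it to $1$.

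\begin{proposition}\label{PROP:Cantor}
Condition (b) of Proposition~\ref{PROP:collapse} holds, and $\cH_q\cong\bigoplus_{|F|=q}J_F$ as $S$-graded groups.
\end{proposition}

\begin{proof}
Let $R=\Lambda[C(X,\N_0)]$. Then $A_q=\bigotimes_{\Z^q}R$, and $A_\bullet$ is the standard model for the homotopy colimit of the $\Z$-action on $R$, formed in $S$-graded simplicial rings. Since $B\Z$ is a circle, this is the homotopy coequalizer of the identity and $\varphi_*$. So $\cH_*$ is the Hochschild homology of $R$ with coefficients in $R$, where one of the two actions is twisted by $\varphi_*$.

Let $\cP_n'$ be obtained from $\cP_n$ by merging the top levels into the single set $\varphi^{-1}(B_n)$, the \emph{roof}. These partitions are again successively finer, and they generate the topology. Put $R_n=\Lambda^{\otimes\cP_n}$ and $R_n'=\Lambda^{\otimes\cP_n'}$. Refinement and $\varphi$ give homomorphisms $u,v\colon R_n'\to R_n$. Then $\cH_*$ is the direct limit of the algebras $\cH^n_*=HH_*(R_n',R_n)$.

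Now $\cH_*^n$ is the Koszul homology of the elements $h_k[\varphi(U)]-h_k[U]$ of $R_n$, for $U\in\cP_n'$ and $k\in\N$. Those for which $U$ is not the roof belong to a system of polynomial generators of $R_n$. The quotient by them is $\Lambda[\N_0^{r_n}]$, and the remaining elements vanish in this quotient. Hence $\cH_0^n=\Lambda[\N_0^{r_n}]$, and $\cH_*^n$ is the exterior algebra on the free module $\cH_1^n$. Passing to the limit proves (b).

To find the connecting maps, we use the natural map to K\"ahler differentials given by $a\otimes b\mapsto a\,db$,
$$
 \delta\colon\cH_1^n\longrightarrow\ker\big(v_*-u_*\colon\cH_0^n\otimes_{R_n'}\Omega^1_{R_n'}\to\cH_0^n\otimes_{R_n}\Omega^1_{R_n}\big).
$$
The domain of $v_*-u_*$ has one summand $\cH_0^n\otimes_\Lambda\Omega^1_\Lambda$ for each $U\in\cP_n'$. By the previous paragraph, $\delta$ followed by the projection to the roof summand is bijective, and $v_*-u_*$ is injective on the sum of the other summands. So $\delta$ is bijective, and elements of the kernel form a basis if their roof components do.

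The forms $\eta_k=d\psi_k/k$ are the coefficients of $h(t)^{-1}\sum_lt^l\,dh_l$. They arise from the $dh_k$ by a unitriangular matrix, so they form a basis of $\Omega^1_\Lambda$. Let $\eta_k[U]$ be the image of $\eta_k$ under $f\mapsto f[U]$. From $\psi_k[U\sqcup U']=\psi_k[U]\psi_k[U']$ we get $\eta_k[U\sqcup U']=\psi_k[U]\eta_k[U']+\psi_k[U']\eta_k[U]$. Consequently, the expression
$$
 \theta_{n,k}=\sum_{U\in\cP_n'}\psi_k\big[b_n-[U]\big]\,\eta_k[U]
$$
does not change when the partition is refined. As $\cP_n$ refines both $\cP_n'$ and $\varphi(\cP_n')$, we have $u_*\theta_{n,k}=v_*\theta_{n,k}$. The roof component of $\theta_{n,k}$ is $\eta_k$. So the $\theta_{n,k}$, $k\in\N$, form a basis of $\cH_1^n$, with $\theta_{n,k}$ of $S$-degree $kb_n$. Refining to $\cP'_{n+1}$ shows that $\theta_{n,k}\mapsto\psi_k[b_n-b_{n+1}]\,\theta_{n+1,k}$. Since $\Lambda[S]$ is an integral domain, the maps $\bigwedge_{k\in F}\theta_{n,k}\mapsto\prod_{k\in F}\psi_k[b_n]\in J_F$ induce the desired isomorphism in the limit.
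\end{proof}

The group $\Gamma$ is amenable by \cite{JM}, so it satisfies the Baum-Connes conjecture by \cite{HK}. Theorem~\ref{THM:Cantor} now follows from Propositions~\ref{PROP:collapse} and \ref{PROP:Cantor}.

\begin{remark}
The Baum-Connes conjecture for $\Gamma$ enters only in the last step. Without it, Theorem~\ref{THM:main} still computes $K^{\rm top}_*(\Gamma)$. For example, Brin's groups $nV$ are full groups of purely infinite minimal groupoids with torsion-free isotropy and vanishing homology (see \cite{Li2}). Hence $K_*^{\rm top}(nV)$ is given by the groups in Corollary~\ref{COR:V}.
\end{remark}

\begin{remark}
Groups with the Haagerup property are K-amenable \cite{Tu}. So Corollaries~\ref{COR:HT} and \ref{COR:V} also hold for the full group C*-algebras.
\end{remark}

\end{document}
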